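\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\GG}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\E}{\mathrm{E}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Ball}{Ball}

\title{An approximation metatheorem for connectivity problems in minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an approximation metatheorem for minimization problems that combine connectivity with local constraints.
In every proper minor-closed class, there is a randomized PTAS for finding a connected vertex set of minimum weight
subject to any fixed list of positive first-order conditions whose quantifiers range over neighbors.
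Each condition is required to hold at a number of vertices given in the input. In particular, we obtain a PTAS for
\begin{itemize}
\item vertex-weighted \textsc{Group Steiner Tree} in planar graphs with groups on distinct faces,
\item its analogue in every proper minor-closed class, with penalties and a quota, and
\item weighted connected distance-$r$ domination of any given set of vertices, or of a given number of them, in these classes.
\end{itemize}
The main tool is a random overlay of treewidth $O(\varepsilon^{-1}\log n)$ that preserves the local constraints and
to which every connected set lifts with expected weight increased by a factor of at most $1+\varepsilon$.
\end{abstract}

\section{Introduction}

Many optimization problems ask for a cheap connected set of vertices that serves the rest of the graph.
The set may have to contain given terminals (\textsc{Steiner Tree}), come close to given vertices
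(\textsc{Connected Distance-$r$ Domination}), or touch each of given groups (\textsc{Group Steiner Tree}).
With vertex weights, already the first problem is as hard to approximate as \textsc{Set Cover}~\cite{kleinravi}.
With arbitrary groups, the third one is hard even in trees~\cite{halperin}.
One therefore has to restrict both the graph and the way the constraints are laid out on it.

Without the connectivity requirement, such restricted settings are covered by metatheorems.
Dawar, Grohe, Kreutzer and Schweikardt~\cite{dawar} gave polynomial-time approximation schemes (PTASes) for
first-order definable problems in proper minor-closed classes. Dvo\v{r}\'ak~\cite{meta} treated weighted monotone maximization problems
in much more general classes, and asked what can be done for minimization. These results rest on the locality of first-order logic,
and they do not apply to the problems above. Approximation schemes for connectivity problems have instead been designed
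for individual problems, mostly in planar graphs or for edge weights; see Section~\ref{sec-related}.
We give a metatheorem that handles connectivity, vertex weights and local constraints at once.

Let $I$ be a finite index set containing $1$, let $X_i$ for $i\in I$ be unary predicate symbols, and let $\sigma$ be a finite set
of further unary predicate symbols. \emph{Positive local formulas} have one free variable $x$ and are built as follows.
\begin{itemize}
\item $X_i(x)$ for $i\in I$, and $P(x)$ and $\lnot P(x)$ for $P\in\sigma$, are formulas of \emph{depth} $0$.
\item The conjunction and the disjunction of two formulas are formulas, whose depth is the larger of the two depths.
\item If $\psi$ has depth $d$ and $a$ is a non-negative integer, then ``at least $a$ neighbors $y$ of $x$ satisfy $\psi(y)$'' and
``all but at most $a$ neighbors $y$ of $x$ satisfy $\psi(y)$'' are formulas of depth $d+1$.
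\end{itemize}
These are the formulas of graded modal logic in which the symbols $X_i$ occur only positively.

Fix such formulas $\psi_1,\ldots,\psi_m$, a graph $G$ with an interpretation of $\sigma$, and integers $k_1,\ldots,k_m$.
A tuple $A_I=\{A_i:i\in I\}$ of subsets of $V(G)$ is \emph{feasible} if
\begin{itemize}
\item $G[A_1]$ is connected or empty, and
\item for each $j$, at least $k_j$ vertices satisfy $\psi_j$ when each $X_i$ is interpreted as $A_i$.
\end{itemize}
Given weights $w_i:V(G)\to\mathbb{Z}_0^+$ for $i\in I$, the \emph{weight} of $A_I$ is $\sum_{i\in I}\sum_{v\in A_i}w_i(v)$,
and $\mathrm{MIN}$ denotes the minimum weight of a feasible tuple.

\begin{theorem}\label{thm-main}
Let $\psi_1,\ldots,\psi_m$ be positive local formulas and let $\GG$ be a proper minor-closed class.
There exists a randomized algorithm that, given
\begin{itemize}
\item a graph $G\in\GG$ with an interpretation of $\sigma$,
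\item weights $w_i:V(G)\to\mathbb{Z}_0^+$ for $i\in I$,
\item integers $k_1,\ldots,k_m$ for which a feasible tuple exists, and
\item a positive integer $o$,
\end{itemize}
returns a feasible tuple whose weight is at most $\bigl(1+\tfrac1o\bigr)\cdot\mathrm{MIN}$ with probability at least $1/2$.
The expected running time is $N^{O(o)}$, where $N$ is the size of the input.
\end{theorem}

For example, the formula $P(x)\land X_1(x)$ describes vertex-weighted \textsc{Steiner Tree} and \textsc{$k$-MST}.
Nesting ``$x$ or a neighbor of $x$ satisfies \ldots'' $r$ times describes distance-$r$ domination of the vertices in $P$,
either of all of them or of a given number. The formula ``$X_1(x)$, or all but at most $a$ neighbors of $x$ are in $X_1$''
describes connected vertex cover and connected deletion to maximum degree $a$. Replacing $\psi(x)$ by $\psi(x)\lor X_2(x)$
allows a constraint to be waived for a penalty. The following case is of particular interest.

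\begin{corollary}\label{cor-group}
For every $h$, the following problem has a randomized PTAS. The input consists of
\begin{itemize}
\item a graph $G$ with non-negative weights on vertices and edges,
\item groups $S_1,\ldots,S_g\subseteq V(G)$ with non-negative penalties, such that adding for each group a new vertex adjacent to its members
results in a $K_h$-minor-free graph, and
\item an integer $k\le g$.
\end{itemize}
The task is to find a tree in $G$ intersecting at least $k$ groups that minimizes its weight plus the penalties of the missed groups.
\end{corollary}

Consider the special case where $G$ is a plane graph, the groups lie on distinct faces, $k=g$, and only the edges have weights.
For this case, Demaine, Hajiaghayi and Klein~\cite{dhk} gave an $O(\log n\,\mathrm{polyloglog}\,n)$-approximation,
and Bateni, Demaine, Hajiaghayi and Marx~\cite{bdhm} gave a PTAS. With vertex weights,
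we are not aware of an earlier constant-factor approximation even for plane graphs.

Theorem~\ref{thm-main} does not extend to the fractionally treewidth-fragile classes studied in~\cite{meta}, unless $\mathrm{NP}\subseteq\mathrm{RP}$.
Indeed, consider the graphs obtained from arbitrary $n$-vertex graphs by subdividing each edge $n$ times.
For $o\le n$, deleting every $o$-th vertex of each subdivided edge leaves a forest, and for $o>n$ the treewidth is at most $o$.
So the class is fractionally treewidth-fragile. Yet with weight zero on the new vertices, \textsc{Steiner Tree} is as hard in this class as in general graphs.

Two questions remain. Our logic is a proper fragment of first-order logic. The overlays used in the proof contain several copies of some vertices,
and so they cannot test whether two witnesses reached along different paths are equal.
\begin{problem}
Does Theorem~\ref{thm-main} hold for all first-order formulas in which the symbols $X_i$ occur only positively?
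\end{problem}
Also, the degree of the polynomial in our running time depends on the precision.
\begin{problem}
Can the running time in Theorem~\ref{thm-main} be improved to $f(o)\cdot N^{O(1)}$?
\end{problem}

\subsection{Proof outline}

For a function $g$ on vertices and a set or a path $S$, we write $g(S)$ for the sum of $g$ over the vertices of $S$.
A set of vertices is \emph{connected} if it induces a connected subgraph, and $N[S]$ is the closed neighborhood of $S$.
Logarithms are binary. The proof has three ingredients.

\textbf{(1) Overlays that preserve connected sets.}
The following notion is a variant of the overlays of~\cite{thin}. An \emph{$r$-overlay} of a graph $G$ is a graph $G'$ with a homomorphism $f:G'\to G$.
The vertices of $f^{-1}(v)$ are the \emph{copies} of $v$, and they inherit the weights and the predicates of $v$.
The overlay carries the following additional data.
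\begin{itemize}
\item Each copy $p$ has a \emph{level} $\lev(p)\in\{-1,0,\ldots,r\}$. Copies of non-negative level are \emph{active}.
\item Each vertex of $G$ has one \emph{main copy}, whose level is $r$.
\item For each copy $p$ of positive level and each neighbor $u$ of $f(p)$ in $G$, one copy of $u$ is \emph{selected} for $p$.
It is adjacent to $p$ in $G'$ and its level is at least $\lev(p)-1$.
\end{itemize}
Our main structural result is as follows.

\begin{theorem}\label{thm-overlay}
For all positive integers $h$ and $r$, there exists a randomized algorithm that, given
\begin{itemize}
\item a $K_h$-minor-free graph $G$ with $n\ge2$ vertices and weights $w:V(G)\to\mathbb{Z}^+$,
\item a vertex $u_0$, and a positive integer $o$,
\end{itemize}
returns in expected polynomial time an $r$-overlay $G'$ of $G$ and a tree decomposition of $G'$ of width $O(o\log n)$, such that
\begin{itemize}
\item[(a)] the expected number of copies of each vertex is at most $1+1/o$, and
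\item[(b)] for every connected set $O\subseteq V(G)$ containing $u_0$, there is a connected set $O'\subseteq V(G')$ (depending on $G'$)
that contains all active copies of the vertices of $O$ and satisfies $\E[w(O')]\le(1+1/o)\,w(O)$.
\end{itemize}
\end{theorem}

The overlay is built by cutting the graph recursively into two overlapping parts, which are then glued only at $O(t)$ vertices, for $t=\Theta(o\log n)$.
Each other vertex lies in the overlap with probability $O(1/t)$. The difficulty is that an unknown connected set can cross the overlap at many places.
We shape the overlap so that the crossings can be joined to the glued vertices at a cost proportional to the weight that the set already has in the overlap.

\textbf{(2) Evaluating formulas in an overlay.}
Let $A'_I$ be a tuple of subsets of $V(G')$. A positive local formula of depth at most $\lev(p)$ can be evaluated at a copy $p$
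by letting each quantifier range over the selected copies instead of all neighbors.
The copies selected for $p$ correspond bijectively to the neighbors of $f(p)$, and the formula is positive. Induction on the formula thus gives the following.

\begin{observation}\label{obs-eval}
Let $\psi$ be a positive local formula of depth at most $\lev(p)$.
\begin{itemize}
\item If $p$ satisfies $\psi$ for $A'_I$, then $f(p)$ satisfies $\psi$ in $G$ for $\{f(A'_i):i\in I\}$.
\item If $f(p)$ satisfies $\psi$ in $G$ for $A_I$, and each $A'_i$ contains all active copies of the vertices of $A_i$, then $p$ satisfies $\psi$ for $A'_I$.
\end{itemize}
\end{observation}

\textbf{(3) A single-exponential algorithm.} We use the rank-based approach.

\begin{theorem}[Bodlaender, Cygan, Kratsch and Nederlof~\cite{bckn}]\label{thm-rank}
Given a set $\cal A$ of weighted partitions of a $k$-element set, one can find in time $2^{O(k)}|{\cal A}|$ a subset of $\cal A$ of size at most $2^k$
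with the following property. For every partition $\pi$, the minimum weight of a member whose join with $\pi$ has a single part
is the same in the subset as in $\cal A$.
\end{theorem}

Suppose that $\psi_1,\ldots,\psi_m$ have depth at most $r$. A tuple $A'_I$ in an $r$-overlay is \emph{feasible} if $A'_1$ is connected or empty
and for each $j$, at least $k_j$ main copies satisfy $\psi_j$.

\begin{corollary}\label{cor-dp}
Given an $r$-overlay with a tree decomposition of width $k$, a feasible tuple of minimum weight can be found in time $2^{O(k)}$ times a polynomial in the input size.
\end{corollary}
\begin{proof}
Use dynamic programming over a nice tree decomposition in which each edge is introduced once. For each copy $p$ in the bag, a state records
\begin{itemize}
\item the sets $A'_i$ containing $p$,
\item a guessed truth value at $p$ of each subformula of depth at most $\lev(p)$, and
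\item for each subformula, the numbers of processed copies selected for $p$ that satisfy it and that violate it, truncated above the largest constant in the formulas.
\end{itemize}
The guesses are checked when $p$ is forgotten. The state also records the number of forgotten main copies satisfying each $\psi_j$,
and whether a component of $A'_1$ has been completed. This gives $2^{O(k)}(|V(G)|+1)^m$ states.
For each state, we keep the weighted partitions of the vertices of $A'_1$ in the bag into the components of partial solutions.
We prune them by Theorem~\ref{thm-rank} after each step, as in the algorithm for \textsc{Steiner Tree} in~\cite{bckn}.
\end{proof}

These ingredients give the approximation schemes.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $r\ge1$ bound the depth of the formulas and let $n=|V(G)|\ge2$. Replace each weight $w_i(v)$ by $Mw_i(v)+1$, where $M=4o|I|n$.
For each vertex $u_0$, apply Theorem~\ref{thm-overlay} with the new weights $w_1$ and precision $4o$, and then apply Corollary~\ref{cor-dp}.
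Return the image under $f$ of the lightest tuple found. The image of a connected set is connected and taking the image does not increase the weight.
By Observation~\ref{obs-eval}, the returned tuple is feasible. The running time is $N^{O(o)}$.

Let $A_I$ be optimal for the original weights, and let $W\le M\cdot\mathrm{MIN}+|I|n$ be its new weight.
Consider the overlay for a vertex $u_0\in A_1$, or any of the overlays if $A_1$ is empty. Let $A'_1$ be the set given by (b) for $O=A_1$, or the empty set if $A_1$ is empty.
For $i\neq1$, let $A'_i=f^{-1}(A_i)$. By Observation~\ref{obs-eval}, the tuple $A'_I$ is feasible. Its weight is always at least $W$,
and its expected weight is at most $(1+\frac1{4o})W$. By Markov's inequality, the weight is at most $(1+\frac1{2o})W$ with probability at least $1/2$.
In that case, the original weight of the returned tuple is at most $(1+\frac1{2o})(\mathrm{MIN}+\frac1{4o})$.
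This is less than $1$ if $\mathrm{MIN}=0$, and at most $(1+\frac1o)\mathrm{MIN}$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-group}]
We can assume that $h\ge4$ and that some component of $G$ meets $k$ groups. Subdivide each edge of $G$ by a vertex carrying its weight,
and add the group vertices. The resulting graph is $K_h$-minor-free. Let $P$ be the set of group vertices. On them, let $w_2$ be the penalty
and let $w_1$ be more than twice the sum of all weights and penalties of the instance.
Let $\gamma(x)$ say that $x$ has a neighbor in $X_1$. Apply Theorem~\ref{thm-main}, requiring $k$ vertices to satisfy $P(x)\land\gamma(x)$
and $g$ vertices to satisfy $P(x)\land(\gamma(x)\lor X_2(x))$.
\end{proof}

Theorem~\ref{thm-overlay} is proved in Sections~\ref{sec-split} and~\ref{sec-proof}.

\subsection{Minor-closed classes}

Every proper minor-closed class excludes some $K_h$. By a theorem of Mader~\cite{mader}, there is a constant $\nabla=\nabla(h)\ge1$ such that
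each $K_h$-minor-free graph with $n$ vertices has at most $\nabla n$ edges. We need three further results.
The first is a form of the shortcut partition theorem, applied to each component separately.

\begin{theorem}[Chang, Conroy, Le, Milenkovi\'c, Solomon and Than~\cite{shortcut}]\label{thm-shortcut}
For every $h$ there is a positive integer $\tau$ with the following property. Given a $K_h$-minor-free graph with positive edge lengths and $\Delta>0$,
one can find in polynomial time a partition of its vertices such that
\begin{itemize}
\item each part induces a connected subgraph of diameter at most $\Delta$, and
\item if two vertices are at distance at most $\Delta$, then their parts are joined by a path with at most $\tau$ edges in the graph obtained by contracting the parts.
\end{itemize}
\end{theorem}

\begin{theorem}[Lee~\cite{lee}; algorithm by Korhonen and Lokshtanov~\cite{korlok}]\label{thm-lee}
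Let $J$ be the intersection graph of a family of (not necessarily distinct) connected vertex sets in a $K_h$-minor-free graph.
In randomized polynomial time, one can find a set of $O_h(\sqrt{|E(J)|})$ vertices of $J$ whose removal leaves components with at most $\frac23|V(J)|$ vertices each,
provided that $J$ has an edge.
\end{theorem}

The output of this algorithm can be checked, so we treat it as always correct, with polynomial expected running time.

A class has \emph{bounded expansion} if for every $l$, there is a bound on the average degree of the graphs $F$ such that some member of the class
contains $F$ with each edge subdivided at most $l$ times~\cite{nesbook}. Given a linear order on the vertices of a graph,
let $W_\rho(x)$ be the set of vertices $z$ joined to $x$ by a path of length at most $\rho$ on which $z$ is the smallest vertex. In particular, $x\in W_\rho(x)$.

\begin{theorem}[Zhu~\cite{zhu}; algorithm by Dvo\v{r}\'ak~\cite{domin}]\label{thm-wcol}
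For every class with bounded expansion and every $\rho$, there is a constant $c$ and a polynomial-time algorithm that, given a graph from the class,
returns an order in which $|W_\rho(x)|\le c$ for every vertex $x$.
\end{theorem}

\subsection{Related work}\label{sec-related}

Table~\ref{tab-compare} compares the techniques closest to ours.
\begin{itemize}
\item Baker's technique and its descendants~\cite{dawar,thin,bakergame,meta} delete or duplicate a small random part of the graph to reach bounded treewidth.
They handle local constraints, but they do not keep a solution connected.
\item Spanner constructions give a PTAS for edge-weighted \textsc{Steiner Tree} in planar graphs~\cite{bkm}.
Combined with bootstrapping and prize collecting, they also handle groups on faces~\cite{bdhm}.
For vertex weights, primal-dual methods give constant factors for \textsc{Steiner Tree}~\cite{dhk,berman} and for planar \textsc{$k$-MST}~\cite{bls}.
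\item Cohen-Addad, Colin de Verdi\`ere, Klein, Mathieu and Meierfrankenfeld~\cite{ubiq} gave PTASes for weighted connected domination and related problems in graphs of bounded genus.
They need the solutions to be ubiquitous, meaning that contracting a solution leaves bounded treewidth. This fails for Steiner-type constraints.
Their plan is to pay a small fraction of the weight for logarithmic width and then run a single-exponential algorithm. We follow this plan; see also~\cite{flsz}.
\item Minor-free metrics embed into graphs of polylogarithmic treewidth with expected distortion $1+\varepsilon$~\cite{clpp}.
Le~\cite{le} recently reached logarithmic treewidth. He obtained randomized PTASes for the edge-weighted \textsc{Steiner Tree}, its prize-collecting version
and \textsc{$k$-MST} in minor-free graphs, so these special cases of Theorem~\ref{thm-main} are his.
A metric embedding does not retain the groups, whose members may be arbitrarily far apart. Our proof does not use these embeddings.
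\end{itemize}
Several smaller ideas are borrowed as well. The greedy choice of disjoint balls in Section~\ref{sec-proof} goes back to Mettu and Plaxton~\cite{mettu},
and rescaling by the distance to their centers is the idea of a Whitney decomposition.
Low-diameter partitions of minor-free graphs were combined with the sets $W_\rho$ by Bourneuf and Pilipczuk~\cite{scatter}.

\begin{table}
\centering
\begin{tabular}{|p{3cm}|p{2.5cm}||c|c|p{2.6cm}|}
\hline
Technique&Applies to&vertex w.&connected&local constraints\\
\hline\hline
Baker's technique&minor-closed&\checkmark&&\checkmark\\
\hline
Spanners&planar&&\checkmark&groups on faces\\
\hline
Ubiquity&bounded genus&\checkmark&\checkmark&if ubiquitous\\
\hline
Metric embeddings&minor-closed&&\checkmark&\\
\hline
This paper&minor-closed&\checkmark&\checkmark&\checkmark\\
\hline
\end{tabular}
\caption{Techniques for designing approximation schemes for minimization problems.}\label{tab-compare}
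\end{table}

\section{The splitting lemma and its application}\label{sec-split}

Fix positive integers $h$ and $r$ for the rest of the paper. Let $G$ be a graph with positive vertex weights $w$, and let $B\subseteq V(G)$.
A set $O\subseteq V(G)$ is \emph{$B$-rooted} if every component of $G[O]$ intersects $B$.

The \emph{seam} of a partition $(V_1,R,V_2)$ of $V(G)$ is the set of vertices of $G-R$ that are at distance at most $r$ in $G-R$ from both $V_1$ and $V_2$.
Here the distance counts edges, and the parts may be empty. Both ends of an edge between $V_1$ and $V_2$ belong to the seam.

A \emph{$C$-split} is such a partition together with a set $Y\subseteq V(G)\setminus R$ containing the seam,
such that every $B$-rooted set $O$ has a \emph{patch}. This is a set $H\subseteq Y\cup R$ with the following properties:
\begin{itemize}
\item[(P1)] $H$ contains all vertices of $O$ that lie in the seam,
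\item[(P2)] every component of $G[H]$ intersects both $O$ and $R$, and
\item[(P3)] $w(H\setminus(O\cap R))\le C\cdot w(O\cap Y)$.
\end{itemize}

\begin{lemma}\label{lemma-split}
There exist a positive integer $C$ and a randomized polynomial-time algorithm that, given
\begin{itemize}
\item a $K_h$-minor-free graph $G$ with positive vertex weights and sets $B,D\subseteq V(G)$,
\item a positive integer $t$, and
\item a function $\mu:V(G)\to[0,1]$ equal to $1$ on $B$, with $\mu(V(G))\le t^2$,
\end{itemize}
returns a $C$-split such that $|R|\le Ct$, $\mu(Y)\le Ct$, $\mu(y)<1$ for every $y\in Y$, and $|D\cap(V_i\setminus Y)|\le\frac23|D|$ for $i\in\{1,2\}$.
\end{lemma}

We postpone the proof to Section~\ref{sec-proof}. Since $\mu$ is arbitrary, the method of multiplicative weights gives a split that is unlikely to affect any fixed vertex.

\begin{corollary}\label{cor-random}
Let $G$, $B$ and $D$ be as in Lemma~\ref{lemma-split}, and suppose that $t\ge36C$, $|B|\le6Ct$, and $n=|V(G)|>12Ct$.
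In expected polynomial time, we can sample a $C$-split such that
$$|R|\le Ct,\qquad Y\cap B=\emptyset,\qquad|Y|\le n/12,\qquad|D\cap(V_i\setminus Y)|\le\tfrac23|D|\ \text{ for }i\in\{1,2\},$$
and every vertex belongs to $Y$ with probability at most $6C/t$.
\end{corollary}
\begin{proof}
Let $\omega$ be a positive function on $V(G)\setminus B$ with sum $\|\omega\|$. Set $\mu=1$ on $B$, and
$$\mu(v)=\min\Bigl(1,\frac{t^2}{3}\Bigl(\frac{\omega(v)}{\|\omega\|}+\frac1n\Bigr)\Bigr)$$
elsewhere. Then $\mu(V(G))\le\frac23t^2+6Ct\le t^2$. In the split given by Lemma~\ref{lemma-split}, we have $\mu<1$ on $Y$.
Hence $Y\cap B=\emptyset$, $|Y|\le3Cn/t\le n/12$, and $\omega(Y)\le3C\|\omega\|/t$.

Start with $\omega=1$ and perform $M=t\lceil\log n\rceil$ rounds. In each round, find such a split and double $\omega$ on $Y$.
At the end, $\|\omega\|\le n(1+3C/t)^M$. Therefore each vertex belongs to $Y$ in at most $\log n+M\log(1+3C/t)\le6CM/t$ rounds.
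Return one of the $M$ splits uniformly at random.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-overlay}]
Let $L=\lceil10\log n\rceil$, $t=36C^2oL$ and $\lambda=1+12C^2/t$. Then $\lambda^L\le e^{1/(3o)}\le1+1/o$.

We describe a recursive procedure. It takes sets $B\subseteq U\subseteq V(G)$ with $|B|\le6Ct$.
It returns an $r$-overlay of $G[U]$ in which each vertex of $B$ has only one copy, and a tree decomposition with one bag containing all these copies.
We identify the vertices of $B$ with their copies. The initial call has $U=V(G)$ and $B=\{u_0\}$.

If $|U|\le12Ct$, return $G[U]$ itself, with all levels equal to $r$ and with a single bag.
Otherwise, let $D=B$ if $|B|>5Ct$, and $D=U$ if not. Sample a split of $G[U]$ by Corollary~\ref{cor-random}, and for $i\in\{1,2\}$ recurse on
$$U_i=V_i\cup Y\cup R,\qquad B_i=(B\cap V_i)\cup R.$$
If $D=B$, then $|B_i|\le4Ct+Ct=5Ct$. If $D=U$, then $|B_i|\le6Ct$ and $|U_i|\le(\frac23+\frac1{12}+\frac1{12})|U|=\frac56|U|$.
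A call with $D=B$ is never directly followed by another one. So the depth of the recursion is at most $2\log_{6/5}n+2\le L$, and there are polynomially many calls.

\medskip\noindent\emph{Gluing.}
Let $G'_1$ and $G'_2$ be the returned overlays. Form $G'$ from their disjoint union by identifying the two copies of each vertex of $R$.
Since $Y\cap B=\emptyset$, each vertex of $B$ has only one copy in $G'$. Join the two tree decompositions through a new bag $B\cup R$,
adjacent to the bags containing $B_1$ and $B_2$. All bags have size at most $12Ct=O(o\log n)$.

The vertices of $R$ keep level $r$. Let $p$ be a copy in $G'_i$ of a vertex $v\notin R$, and let $e(v)$ be the distance from $v$ to $V_i$ in $G[U]-R$.
The new level of $p$ is the minimum of its old level and $r-e(v)$, or $-1$ if this minimum is negative.
The main copy of a vertex of $V_i$ is its main copy in $G'_i$.

Suppose that the new level of $p$ is positive. Then $e(v)<r$, so each neighbor of $v$ in $G[U]$ lies in $V_i$, in $R$ or in the seam, and thus in $U_i$.
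We keep the copies selected for $p$ in $G'_i$. Their new levels are at least $\lev(p)-1$, because $e$ differs by at most one on adjacent vertices of $G[U]-R$.
For $v\in R$ and a neighbor $u\in V_i$, use the copy of $u$ selected for $v$ in $G'_i$, whose level did not change. For a neighbor $u\in R$, select $u$.
Hence $G'$ is an $r$-overlay of $G[U]$.

\medskip\noindent\emph{The number of copies.}
Consider a call at depth $L-j$. A vertex of $R$ has one copy, and any other vertex is passed to both recursive calls only if it lies in $Y$.
This has probability at most $6C/t\le\lambda-1$. By induction, the expected number of copies of each vertex is at most $\lambda^j$, which gives (a).

\medskip\noindent\emph{Lifting connected sets.}
We prove by induction on $j$ that for every $B$-rooted set $O\subseteq U$, there is a set $O'\subseteq V(G')$ such that
\begin{itemize}
\item[(i)] $O'$ contains all active copies of the vertices of $O$;
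\item[(ii)] every component of $G'[O']$ intersects $O\cap B$, and vertices of $O\cap B$ in the same component of $G[O]$ are in the same component of $G'[O']$; and
\item[(iii)] $\E[w(O')]\le w(O\cap B)+\lambda^jw(O\setminus B)$.
\end{itemize}
For the initial call, this gives (b). If $|U|\le12Ct$, take $O'=O$. Otherwise, condition on the split, let $H$ be a patch for $O$, and let
$$O_i=(O\cap(V_i\cup R))\cup H.$$
The set $O_i$ is $B_i$-rooted. Indeed, every component of $G[H]$ intersects $R$. A path in $G[O]$ from a vertex of $V_i$ to $B$
either stays in $V_i$, or leaves it through an edge to $R$, or leaves it at a vertex of the seam, which belongs to $H$.
Let $O'_i$ be given by the induction hypothesis for $O_i$, and let $O'=O'_1\cup O'_2$.

A copy in $G'_i$ that is active in $G'$ was active in $G'_i$, and it is a copy of a vertex of $V_i$, of $R$ or of the seam.
If this vertex is in $O$, then it is in $O_i$. This proves (i).

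For (ii), let $G^*$ be obtained from disjoint copies of $G[O_1]$ and $G[O_2]$ by identifying the two occurrences of each vertex of $(O\cup H)\cap R$.
Only the vertices of $H\setminus R$ occur twice in $G^*$, and by (P2) their two occurrences lie in the same component.
By (P1), every edge of $G[O]$ occurs in $G^*$. Hence vertices connected in $G[O]$ are connected in $G^*$.
By (P2) again, every component of $G^*$ intersects $O\cap B$.
A path in $G^*$ between vertices of $B\cup R$ splits at the vertices of $R$ into paths, each lying in some $G[O_i]$ and having both ends in $B_i$.
By induction, its ends are thus connected in $G'[O']$. Finally, every component of $G'[O'_i]$ intersects $O_i\cap B_i\subseteq B\cup R$. This proves (ii).

For (iii), observe that $O'_i\supseteq O_i\cap B_i$, and that the union of $O_1\cap B_1$ and $O_2\cap B_2$ is $(O\cap B)\cup((O\cup H)\cap R)$.
By induction and (P3), the conditional expectation of $w(O')-w(O\cap B)$ is at most
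\begin{align*}
&w((O\cap R)\setminus B)+w((H\cap R)\setminus O)+\lambda^{j-1}\bigl(w(O_1\setminus B_1)+w(O_2\setminus B_2)\bigr)\\
&\qquad\le\lambda^{j-1}\bigl(w(O\setminus B)+2w(H\setminus(O\cap R))\bigr)\\
&\qquad\le\lambda^{j-1}\bigl(w(O\setminus B)+2Cw(O\cap Y)\bigr).
\end{align*}
Since $\E[w(O\cap Y)]\le\frac{6C}{t}w(O\setminus B)$, we obtain (iii).
\end{proof}

It remains to prove Lemma~\ref{lemma-split}.

\section{Splitting the graph}\label{sec-proof}

We begin with two consequences of the sparsity of minors.

\begin{lemma}\label{lemma-incid}
Let $P_1,\ldots,P_k$ be disjoint connected sets in a $K_h$-minor-free graph $G$, and let $\mu:V(G)\to[0,1]$. Then
$\sum_j\mu(N[P_j])\le(4\nabla+1)(\mu(V(G))+k)$.
\end{lemma}
\begin{proof}
For $S\subseteq V(G)$, we count the pairs $(y,j)$ with $y\in S\cap N[P_j]$. At most $|S|$ of them have $y\in P_j$.
Choose each set $P_j$ independently with probability $1/2$ and contract the chosen sets.
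Keep the contracted vertices and the vertices of $S$ outside the chosen sets. Each pair with $y\notin P_j$ becomes an edge of this minor with probability at least $1/4$,
and distinct pairs give distinct edges. So there are at most $|S|+4\nabla(|S|+k)$ pairs.
Apply this to $S=\{y:\mu(y)>\alpha\}$ and integrate over $\alpha\in[0,1]$.
\end{proof}

A \emph{hierarchy} in $G$ is a family $\LL$ of non-empty connected vertex sets that includes all singletons,
such that any two members are disjoint or nested and each vertex lies in at most three members. We identify vertices with singletons.
Let $G^\LL$ be the graph on $\LL$ in which two members are adjacent if one contains the other, or if they are adjacent vertices of $G$.
The union of a connected set of members of $G^\LL$ is connected in $G$.

\begin{lemma}\label{lemma-hier}
The graphs $G^\LL$, where $G$ is $K_h$-minor-free and $\LL$ is a hierarchy in $G$, form a class with bounded expansion.
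\end{lemma}
\begin{proof}
Suppose that $G^\LL$ contains a subdivision of $F$ in which each edge is represented by a path with at most $l+2$ vertices.
Discard each edge of $F$ whose path contains a proper superset of one of its ends. A member has at most two proper supersets and the paths are internally disjoint,
so we discard at most $2|V(F)|$ edges. On each remaining path, the inclusion-wise maximal members are pairwise disjoint, include both ends, and have a connected union.

Choose each member of $\LL$ independently with probability $1/2$, and \emph{keep} the chosen members that have no chosen proper superset.
The kept members are pairwise disjoint. A remaining edge of $F$ \emph{survives} if all maximal members of its path are kept, which has probability at least $8^{-(l+2)}$.
Contracting the kept members shows that the surviving edges form a minor of $G$. Hence $|E(F)|\le(2+8^{l+2}\nabla)|V(F)|$.
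\end{proof}

Next, we need a weighted form of Theorem~\ref{thm-lee}.

\begin{lemma}\label{lemma-wsep}
Let $J$ be the intersection graph of a family of connected sets in a $K_h$-minor-free graph, and suppose that $J$ is $d$-degenerate.
Let $c:V(J)\to[0,1]$ and $\nu:V(J)\to\mathbb{Z}_0^+$. In randomized polynomial time, we can find $Z\subseteq V(J)$ with
$c(Z)=O_{h,d}\bigl(\sqrt{c(V(J))+1}\bigr)$ such that every component $J'$ of $J-Z$ has $\nu(V(J'))\le\frac12\nu(V(J))$.
\end{lemma}
\begin{proof}
Let $N=|V(J)|$. Round each value of $c$ up to a positive multiple of $1/N$, which increases the sum by at most $1$.
Consider an induced subgraph $J'$ with $T=c(V(J'))$, and replace each of its sets $z$ by $Nc(z)$ copies.
The new intersection graph has $NT$ vertices. It has at most $(d+1)N^2T$ edges, since $J'$ has an orientation of outdegree at most $d$ and $c\le1$.
Theorem~\ref{thm-lee} gives a separator of size at most $\beta N\sqrt T$, for a constant $\beta=\beta(h,d)\ge1$. (If the graph has no edges and $T\ge(12\beta)^2$, the empty separator works.)

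Let $Z'$ consist of the sets all of whose copies are in the separator, so that $c(Z')\le\beta\sqrt T$.
For a component of $J'-Z'$, the copies of its sets outside the separator induce a connected subgraph.
Hence the sum of $c$ over the component is at most $\frac23T+\beta\sqrt T$, which is at most $\frac34T$ when $T\ge(12\beta)^2$.
For smaller $T$, take $Z'=V(J')$ instead. In both cases $c(Z')\le12\beta\sqrt T$.

Apply this to $J$, and then repeatedly to the component that carries more than half of $\nu(V(J))$, as long as there is one.
Let $Z$ be the union of the removed sets. The bounds on $c(Z')$ decrease geometrically, and the claim follows.
\end{proof}

The next lemma finds a partition whose seam avoids most of a given system of local objects.
A \emph{token} $\theta$ in $G^\LL$ has a non-negative \emph{mass}, a \emph{support} $S_\theta\subseteq\LL$, and a \emph{home}, which is a vertex of $G$ belonging to $S_\theta$.

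\begin{lemma}\label{lemma-token}
For all $a,s\ge1$ there is a constant $C_1$ with the following property. Let $\LL$ be a hierarchy in a $K_h$-minor-free graph $G$ and let $t\ge1$.
Consider a family of tokens of total mass at most $at^2$ such that
\begin{itemize}
\item each support induces a connected subgraph of $G^\LL$ of diameter at most $s$, and
\item for each $z\in\LL$, the tokens whose supports contain $z$ have total mass at most $a$.
\end{itemize}
Let $\cal D$ be a set of tokens. In randomized polynomial time, we can find a partition $(V_1,R_0,V_2)$ of $V(G)$ with $|R_0|\le C_1t$
and a set of \emph{spoiled} tokens of total mass at most $C_1t$, such that
\begin{itemize}
\item every token whose support contains a vertex of the seam is spoiled, and
\item for $i\in\{1,2\}$, at most $\frac23|{\cal D}|$ unspoiled tokens of $\cal D$ have their home in $V_i$.
\end{itemize}
\end{lemma}
\begin{proof}
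Let $\rho=s+r$. By Lemma~\ref{lemma-hier} and Theorem~\ref{thm-wcol}, we can order $\LL$ so that all sets $W_{2\rho+1}(x)$ in $G^\LL$ have size at most a constant $d$.
For $z\in\LL$, let $\Omega_z=\{x\in\LL:z\in W_\rho(x)\}$. This set is connected in $G^\LL$, so the union $\overline\Omega_z$ of its members is connected in $G$.

Let $J$ be the intersection graph of the sets $\overline\Omega_z$, with vertex set $\LL$. Suppose that $z$ and $z'$ are adjacent in $J$ and $z$ is the smaller one.
Then some $x\in\Omega_z$ and $x'\in\Omega_{z'}$ are equal or nested. Joining $z'$ to $z$ through $x'$ and $x$ shows that $z\in W_{2\rho+1}(z')$. Hence $J$ is $d$-degenerate.

Let $c(z)$ be the minimum of $1$ and the total mass of the tokens with home in $\Omega_z$. Then $c(\LL)\le dat^2$.
Let $z_\theta$ be the smallest member of $S_\theta$, and note that $S_\theta\subseteq\Omega_{z_\theta}$.
Let $\nu(z)$ be the number of tokens $\theta\in{\cal D}$ with $z_\theta=z$. Lemma~\ref{lemma-wsep} gives a set $Z$ with $c(Z)=O(t)$.
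Divide the components of $J-Z$ into two sides, each with $\nu$ at most $\frac23|{\cal D}|$.

For $z\notin Z$, put all vertices of $\overline\Omega_z$ on the side of $z$. This is consistent, because intersecting sets lie in the same component.
Put the remaining vertices on the first side. Let $R_0$ be the set of vertices $z$ of $G$ with $z\in Z$ and $c(z)=1$,
and let $V_i$ consist of the vertices on side $i$ that are not in $R_0$. Declare $\theta$ spoiled if for some $z\in Z$,
\begin{itemize}
\item $c(z)<1$ and the home of $\theta$ is in $\Omega_z$, or
\item $c(z)=1$ and $z\in S_\theta$.
\end{itemize}
Then $|R_0|\le c(Z)$ and the spoiled tokens have total mass at most $a\cdot c(Z)$.
If $z_\theta\in Z$, then $\theta$ is spoiled. So the home of an unspoiled token $\theta$ is on the side of $z_\theta$, which gives the last assertion.

Finally, suppose that $S_\theta$ contains a vertex $x$ of the seam. There is a path $P$ of length at most $r$ in $G-R_0$ that starts at $x$ and meets both $V_1$ and $V_2$.
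The set $S_\theta\cup V(P)$ induces a connected subgraph of $G^\LL$ of diameter at most $\rho$. It is therefore contained in $\Omega_z$, where $z$ is its smallest member.
As $\overline\Omega_z$ meets both sides, we have $z\in Z$. If $c(z)<1$, then $\theta$ is spoiled by the first rule.
If $c(z)=1$, then $z$ is not a vertex of $P$, since $P$ avoids $R_0$. Thus $z\in S_\theta$, and $\theta$ is spoiled by the second rule.
\end{proof}

We now construct tokens that describe all vertices a patch may need.

\begin{proof}[Proof of Lemma~\ref{lemma-split}]
The weight of a path is the sum of the weights of all its vertices. Let $\tau$ be given by Theorem~\ref{thm-shortcut}, and let
$\delta=1/(16\tau+8)$ and $a_0=2(4\nabla+1)$.

\medskip\noindent\emph{Centers.}
Let $\Ball(x,\rho)$ be the set of vertices joined to $x$ by a path of weight at most $\rho$. Call this ball \emph{large} if $\mu(N[\Ball(x,\rho)])>a_0$.
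For each vertex $x$ that has a large ball, let $\rho(x)$ be the least radius of such a ball.
Go through these vertices in non-decreasing order of $\rho(x)$, and select $x$ if $\Ball(x,\rho(x))$ is disjoint from the balls of the previously selected vertices.
By Lemma~\ref{lemma-incid}, at most $t^2$ vertices are selected. Let $Q$ consist of them and of $B$, so that $|Q|\le2t^2$.

Let $d(x)$ be the minimum weight of a path from $x$ to $Q$, and let $V_0$ be the set of vertices for which it is finite.
If $\rho(x)$ is defined, then $\Ball(x,\rho(x))$ meets a selected ball of radius at most $\rho(x)$, and thus $d(x)\le2\rho(x)$. Consequently,
\begin{equation}\label{eq-ball}
\mu(N[\Ball(x,d(x)/3)])\le a_0\qquad\text{for every }x\in V_0.
\end{equation}

\noindent\emph{Cells.}
For $v\in V_0$, let $\ell(v)=w(v)/d(v)$. Then $0<\ell(v)\le1$, and $\ell=1$ on $Q$. For adjacent $u,v\in V_0$ we have $d(u)\le w(u)+d(v)$, that is,
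\begin{equation}\label{eq-lip}
d(v)\ge(1-\ell(u))\,d(u).
\end{equation}
Hence, if $P$ is a path in $G[V_0]$ with $\ell(P)\le1/4$, then for all $u,v\in V(P)$,
\begin{equation}\label{eq-short}
d(v)\le\tfrac43d(u)\qquad\text{and}\qquad w(P)\le d(u)/3.
\end{equation}

A vertex $v\in V_0$ is \emph{light} if $\ell(v)<\delta$. Let $G_0$ be the subgraph induced by the light vertices, where the edge $uv$ has length $\ell(u)+\ell(v)<2\delta$.
Apply Theorem~\ref{thm-shortcut} to $G_0$ with $\Delta=2\delta$, and call the parts \emph{light cells}. Every other vertex of $G$ forms a cell by itself.
Let $\Gamma$ and $\Gamma_0$ be obtained from $G$ and $G_0$ by contracting the cells. Two light cells are \emph{close} if their distance in $\Gamma_0$ is at most $\tau$; each light cell is close to itself.
Any two vertices of close cells are joined in $G_0$ by a path of length at most $(2\tau+1)\Delta=1/4$, and \eqref{eq-short} applies to this path.
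For two vertices of the same cell, the path can be taken inside the cell. Together with \eqref{eq-ball}, this gives the following.
\begin{itemize}
\item[(C1)] For each light cell $b$, the union of the sets $N[b']$ over the cells $b'$ close to $b$ has $\mu$ at most $a_0$. In particular, $\mu(b)\le a_0$ for every cell $b$.
\end{itemize}

Let $x_0\ldots x_k$ be a path ending in $Q$. Its \emph{initial segment} is $x_0\ldots x_j$, where $j$ is the least index with $\ell(x_0)+\dots+\ell(x_j)\ge\delta$.
Such an index exists because $\ell(x_k)=1$. The choice of $j$ implies the following.
\begin{itemize}
\item[(C2)] The vertices $x_0,\ldots,x_{j-1}$ are light and at distance less than $2\delta$ from $x_0$ in $G_0$. Hence their cells are close to the cell of $x_0$.
\end{itemize}

\noindent\emph{Tails.}
For a cell $b\subseteq V_0$, let $d(b)$ here denote the maximum of $d$ on $b$. Any two vertices of $b$ are joined inside $b$ by a path of weight at most $d(b)$.
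Let $\hat d(b)$ be the minimum sum of the values $d(b')$ along a path in $\Gamma$ from $b$ to a vertex of $Q$.
Let $F$ be a corresponding shortest path forest on the cells contained in $V_0$, rooted at the vertices of $Q$. Writing $b_x$ for the cell of $x$, we claim that
\begin{equation}\label{eq-tail}
\hat d(b_x)\le C_2\,d(x)\qquad\text{for every }x\in V_0,\text{ where }C_2=3(\tau+2)/\delta.
\end{equation}
We use induction on $d(x)$. Let $x=x_0,\ldots,x_k$ be a lightest path from $x$ to $Q$, with initial segment $x_0\ldots x_j$.
Along this path, $d(x_{i+1})=(1-\ell(x_i))d(x_i)$. By (C2) and \eqref{eq-short}, the cells of $x_0$ and $x_j$ are joined in $\Gamma$ by a path with at most $\tau+2$ cells,
each with $d(b)\le\frac43d(x)$. If $j=k$, this proves the claim. Otherwise $d(x_{j+1})\le e^{-\delta}d(x)\le(1-\delta/2)d(x)$, and so
$$\hat d(b_x)\le\tfrac43(\tau+2)d(x)+C_2(1-\delta/2)d(x)\le C_2d(x).$$

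Process $F$ from the leaves to the roots. \emph{Mark} a cell if it is a root, or if the union of the cell and of the unmarked descendants reachable from it
through unmarked cells has $\mu$ greater than $1$. At most $|Q|+t^2\le3t^2$ cells are marked.
A \emph{branch} is the union of the cells in a component of $F$ minus the marked cells. Each branch is connected, has $\mu$ at most $1$,
and \emph{hangs} at one marked cell, namely the parent of its top cell. In each marked cell, choose one vertex as its \emph{portal}.

For $x\in V_0$, follow $F$ from $b_x$ to the nearest marked cell, which may be $b_x$ itself.
This yields a path $T(x)$ in $G$ from $x$ to the portal of that cell, which we call the \emph{tail} of $x$.
It is contained in the marked cell and the branch of $x$, if any. By \eqref{eq-tail}, we can choose it so that $w(T(x))\le C_2d(x)$.

\medskip\noindent\emph{Tokens.}
The singletons, the cells and the branches form a hierarchy $\LL$. For each vertex $y$, create a token of mass $\mu(y)$ with home $y$.
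Its support consists of $y$ and of all members of $\LL$ contained in one of the following sets:
\begin{itemize}
\item[($\alpha$)] a light cell close to a light cell that meets $N[y]$;
\item[($\beta$)] the branch containing $y$, if there is one;
\item[($\gamma$)] if $b_y$ is marked, the cell $b_y$ or a branch hanging at it.
\end{itemize}
For each marked cell $b$, also create a token of mass $1$ whose home is the portal of $b$.
Its support consists of the members of $\LL$ contained in $b$ or in a branch hanging at $b$.

The total mass is at most $4t^2$. An edge of $\Gamma$ corresponds to a path of length at most three in $G^\LL$.
Hence every member of a support is joined to the home by a path of length at most $3\tau+5$ inside the support.
Next, fix $z\in\LL$ and consider the tokens whose supports contain $z$. The token of $z$, if $z$ is a vertex, has mass at most $1$.
The tokens that contain $z$ by ($\alpha$) have total mass at most $a_0$, by (C1). Those that contain it by ($\beta$) have total mass at most $1$.
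Those that contain it by ($\gamma$) have their homes in a single cell, so their total mass is at most $a_0$. Finally, at most one token of a marked cell contains $z$.

We can thus apply Lemma~\ref{lemma-token} with $a=2a_0+3$ and $s=6\tau+10$, where $\cal D$ consists of the tokens of the vertices of $D$.
Let $R$ consist of $R_0$ and the homes of the spoiled tokens of mass $1$, and remove the vertices of $R$ from $V_1$ and $V_2$. This can only shrink the seam.
Let $Y$ be the set of homes of spoiled tokens that are not in $R$. Then $|R|\le2C_1t$, $\mu(Y)\le C_1t$, $\mu<1$ on $Y$, and $|D\cap(V_i\setminus Y)|\le\frac23|D|$.
Moreover, for each vertex $x$ of the seam, every token whose support contains $x$ is spoiled. Therefore
\begin{itemize}
\item $x\in Y$;
\item if $x\in V_0$, then $T(x)$ is contained in $Y\cup R$, by ($\beta$) and ($\gamma$), and it ends in $R$; and
\item the initial segment of any path from $x$ to $Q$ is contained in $Y\cup R$, by (C2) and ($\alpha$).
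\end{itemize}

\noindent\emph{The patch.}
Let $O$ be a $B$-rooted set. Since $B\subseteq Q$, we have $O\subseteq V_0$. For each vertex $x\in O$ in the seam, choose a path in $G[O]$ from $x$ to $B$,
and let $P(x)=x_0\ldots x_j$ be its initial segment. By \eqref{eq-lip}, we have $d(x_i)\ge(1-\delta)d(x)$ for $i\le j$. Hence
$$w(P(x))=\sum_{i\le j}\ell(x_i)d(x_i)\ge\delta(1-\delta)d(x)\ge\tfrac{\delta}{2}\,d(x).$$
Let $H_0\subseteq O\cap(Y\cup R)$ be the union of the vertex sets of these segments.
For each component $K$ of $G[H_0]$ that is disjoint from $R$, choose a vertex $x$ with $P(x)\subseteq K$ and add the tail $T(x)$.
Its weight is at most $C_2d(x)\le(2C_2/\delta)\,w(V(K))$. Let $H$ be the resulting set.

Then $H\subseteq Y\cup R$, and (P1) and (P2) hold. The components $K$ are pairwise disjoint and contained in $O\cap Y$, and so
$$w(H\setminus(O\cap R))\le(1+2C_2/\delta)\,w(O\cap Y).$$
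The lemma follows for any integer $C\ge\max(2C_1,1+2C_2/\delta)$.
\end{proof}

\end{document}
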